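\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ps}{p^{\star}}
\newcommand{\js}{j^{\star}}
\newcommand{\dout}{\delta_{\mathrm{out}}}
\newcommand{\Cdet}{C^{\mathrm{det}}_p}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\hash}{hash}
\DeclareMathOperator{\vote}{vote}

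\title{Linear-time codes that achieve the capacity of\\ online (causal) channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
An online (or ``causal'') channel corrupts up to $pn$ symbols of a codeword of length $n$, and has to decide on each symbol before it sees the later ones. Chen, Jaggi and Langberg determined the capacity of the binary online bit-flip and erasure channels. Their codes are not explicit, are decoded in exponential time, and use $\Theta(n)$ private random bits. They asked whether efficient codes achieve the same rates.

We give explicit codes that achieve these capacities, for every $p$, with linear-time encoding and decoding. The channel may be computationally unbounded and may know the message. The result holds over every alphabet and for any mixture of errors and erasures. To reach error probability $2^{-r}$, for any $r$ up to a constant fraction of $n$, the encoder needs only $O(r)$ random bits.

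For both binary channels we also show that $r-O(1)$ random bits are necessary near capacity, even for a uniformly random message. In particular, deterministic codes do not achieve capacity. This answers a question of Dey, Jaggi, Langberg and Sarwate.
\end{abstract}

\section{Introduction}

The rate at which one can communicate through an adversarial channel depends on what the adversary sees. An \emph{oblivious} adversary sees nothing of the codeword, and an \emph{omniscient} adversary sees all of it before acting. A \emph{causal} (or \emph{online}) adversary lies between the two: he watches the transmission and corrupts it as it goes by. The monograph \cite{survey} surveys these models.

This paper concerns the causal model. Alice encodes a message as a word $(x_1,\dots,x_n)$ over an alphabet of size $q$, possibly with the help of private random bits. The adversary, Calvin, may change $pn$ symbols and erase $\ps n$ symbols, and his action on $x_i$ depends only on $x_1,\dots,x_i$. The receiver, Bob, shares no secret with Alice and must recover the message with high probability.

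Let $\beta=1-1/q$, let $H_q$ be the $q$-ary entropy function, and let $H=H_2$. Chen, Jaggi and Langberg showed that for $2p+\ps<\beta$ the capacity is
\begin{equation}\label{eq:cap}
C=\min_{\bar p\in[0,p]}\alpha(\bar p)\left(1-H_q\left(\frac{\bar p}{\alpha(\bar p)}\right)\right),
\qquad \alpha(\bar p)=1-\frac{2(p-\bar p)+\ps}{\beta},
\end{equation}
and that otherwise it is zero. The binary bit-flip channel ($q=2$, $\ps=0$) and the binary erasure channel ($q=2$, $p=0$) are treated in \cite{CJL15}, and the general case in \cite{CJL19}. Both papers use random coding. We determine how much time and how much randomness are needed to achieve these rates.

\subsection{Our Results}

Our main theorem solves the problem of efficient capacity-achieving codes, posed in the conclusion of \cite{CJL15}, over the whole range of parameters.

\begin{theorem}\label{thm:main}
Let $q\ge2$, let $p,\ps\ge 0$ satisfy $2p+\ps<\beta$, and let $0<R<C$. There is a constant $c$ such that, for all sufficiently large $n$ and all $1\le r\le n/c$, there is an explicit code of length $n$ and rate at least $R$ with the following properties.
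\begin{enumerate}
\item Encoding and decoding take time at most $cn$.
\item The encoder uses at most $cr$ random bits, and the decoder uses none.
\item For every message and every causal adversary, the probability of error is at most $2^{-r}$. This remains true if the adversary can look $n/c$ symbols ahead.
\end{enumerate}
\end{theorem}

With $r=n/c$ the error is exponentially small, as in \cite{CJL15,CJL19}. At the other end, any unbounded number of random bits suffices to achieve capacity.

The next two theorems are about the binary bit-flip channel with $0<p<1/4$ and the binary erasure channel with $0<p<1/2$. In both, $p$ denotes the fraction of corrupted bits and $C_p$ the capacity; for erasures $C_p=1-2p$. The first shows that the randomness in Theorem~\ref{thm:main} is optimal up to a constant factor.

\begin{theorem}\label{thm:rand}
For each of these channels there is $c>0$ such that the following holds for all sufficiently large $n$. Every code of rate at least $C_p-c$ whose encoder uses $r\ge0$ random bits has average probability of error at least $c2^{-r}$ against some causal adversary who does not know the message.
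\end{theorem}

We can also locate the capacity $\Cdet$ of deterministic codes under average error. Let $A(n,d)$ be the largest size of a binary code of length $n$ and distance at least $d$, and let $R_2(\delta)=\limsup_n\frac1n\log_2A(n,\delta n)$. For erasures put $\omega=2p$ and $I(\rho)=1-\rho$. For bit-flips put $\omega=4p$ and $I(\rho)=1-H(\rho)$. Define
\begin{equation}\label{eq:U}
U_p[f]=\inf_{\rho}\big\{(1-\omega)I(\rho)+\omega f(\delta_\rho)\big\},
\qquad \delta_\rho=\frac12-\frac{(1-\omega)\rho}{2p},
\end{equation}
where the infimum is over all $\rho\in[0,1]$ with $\delta_\rho\ge0$.

\begin{theorem}\label{thm:det}
For each of these channels, $U_p[1-H]\le \Cdet\le U_p[R_2]<C_p$.
\end{theorem}

The two bounds on $\Cdet$ coincide if the Gilbert--Varshamov bound $R_2\ge1-H$ is tight. For erasures with $p\le3/7$ they give, unconditionally,
\[
1-2.17p\ \le\ 1-p\log_2(9/2)\ \le\ \Cdet\ \le\ 1-2.05p .
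\]
Here the infimum defining $U_p[1-H]$ is attained at $\delta_\rho=1/3$, and the upper bound uses \eqref{eq:mrrw} below at $\delta_\rho=0.44$.

\subsection{Previous Work}

Upper bounds for causal bit-flips were proved by Langberg, Jaggi and Dey \cite{LJD09} and by Dey {\it et al.}~\cite{DJLS13}, and for causal erasures by Bassily and Smith \cite{BS14}. The codes of \cite{CJL15} match the last two. The characterization was extended to $q$-ary errors and erasures in \cite{CJL19}, and to a class of state-deterministic arbitrarily varying channels by Zhang {\it et al.}~\cite{ZJLS22}. All of these achievability proofs use unstructured codebooks and exhaustive search. We know of no earlier polynomial-time codes that achieve the capacity of the binary causal channels.

Efficient codes of optimal rate are known for weaker adversaries. Guruswami and Smith \cite{GS16} constructed them for oblivious channels, and Shaltiel and Silbak \cite{SS21} for online channels with memory $n^{\delta}$, for a small $\delta>0$. These constructions conceal control information from the channel, and their analysis depends on its limited view or memory. The scheme of \cite{CJL15} instead relies on list decoding at capacity. Doing that efficiently over the binary alphabet is a well-known open problem \cite{KR26}. We use causality to avoid it.

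For deterministic encoders, Haviv and Langberg \cite{HL11} beat the Gilbert--Varshamov bound for bit-flips in a range of $p$. The erasure codes of \cite{BS14} can also be read as deterministic codes, and have rate $1-p/\log_2(4/3)\approx1-2.41p$ for $p\le0.38$. Dey {\it et al.}~\cite{DJLS16} proved that private randomness increases the capacity when an erasing adversary is delayed by one bit. They asked whether deterministic codes achieve $1-2p$ when there is no delay. By Theorem~\ref{thm:det} they do not. We use only the classical upper bounds on $R_2$; the recent improvements (see \cite{AG26,Barg26}) can be substituted in \eqref{eq:U}.

\subsection{Proof Technique}

We keep two ideas of \cite{CJL15}. The codeword consists of a constant number of \emph{chunks}, each with fresh secrets. Bob forms lists from a prefix, tests them on the suffix, and lengthens the prefix until a test succeeds. In our code both steps are carried out on objects of constant size.

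Alice splits an outer codeword into constant-size \emph{packets}. If she encoded the packets in fixed groups, Calvin would destroy some of the groups, and the symbols spent on the other groups would be wasted. The new idea is to let the groups grow during the transmission. Before each chunk, Alice merges the current groups at random, $D$ at a time, along the edges of an expander. The chunk then carries one short block for each merged group.

Symbols are wasted only on a group whose content Bob has already narrowed down to a short list. Calvin cannot foresee the next merge, so the packets that Bob is still missing end up spread evenly over the new groups. Hence, whenever a fraction of a chunk is wasted, about the same fraction of the missing packets is found. So either the total waste is negligible or almost all packets are found. Later blocks also carry fresh hashes of the packets, and these let Bob choose from each packet's list by a weighted vote.

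The other ingredients are familiar: concatenation \cite{For66}, likelihood scores as in sequential decoding \cite{Fano63}, random permutations to even out errors \cite{Lip94,GS16}, voting over an expander \cite{ABNNR92,GI05}, and hashing to select from a list \cite{Gur03,Lan04}.

For the lower bound on randomness we combine two attacks. The wait-and-push attack of \cite{LJD09,BS14} succeeds unless a prefix of length about $(1-\omega)n$ nearly determines the codeword. If it does, Calvin guesses the codeword and is omniscient on the suffix, where bounds on $R_2$ apply. Waiting and then guessing is also used, for authentication, by Bakshi {\it et al.}~\cite{BPDK26}. Our deterministic codes refine the two-step codes of \cite{HL11,BS14} by withholding a small part of the message until time about $(1-\omega)n$.

\subsection{Structure}

Section~\ref{sec:model} defines the channel, the encoder and the decoder. Section~\ref{sec:analysis} outlines the analysis. Appendix~\ref{app:code} contains the claims and proofs for Theorem~\ref{thm:main}. Appendix~\ref{app:rand} proves Theorems~\ref{thm:rand} and~\ref{thm:det} and can be read independently.

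\section{Model}\label{sec:model}

\paragraph{Channel model:}
Write $[n]=\{1,\dots,n\}$, $\cX=\Z_q$ and $\cY=\cX\cup\{\Lambda\}$, where $\Lambda$ is an erasure. A code with message set $\cU$ and $r$ random bits consists of an encoder $\cU\times\{0,1\}^r\to\cX^n$ and a decoder $\cY^n\to\cU$. Its rate is $\frac1n\log_q|\cU|$. A causal adversary knows the code. He computes $y_i$ from $x_1,\dots,x_i$ and his own coins, and never exceeds $pn$ errors or $\ps n$ erasures. With lookahead $d$ he may also use $x_{i+1},\dots,x_{i+d}$. In Theorem~\ref{thm:main} the message is fixed and known to him. For \emph{average} error the message is uniform and he is not told it.

Time is measured on a RAM with words of $O(\log n)$ bits. A code is \emph{explicit} if, for fixed $q,p,\ps,R$, it can be constructed deterministically in time polynomial in $n$.

\paragraph{Components:}
We use two known results. For a function $f$ on a finite set, $\avg f$, $\|f\|_1$ and $\|f\|_2$ refer to the uniform probability measure.

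\begin{lemma}[{Even powers of the Margulis graphs; \cite[Theorem 8.2]{HLW06}}]\label{lem:exp}
For every $\lambda>0$ there is a power $D$ of $64$ such that, for every perfect square $M$, there is an explicit $D$-regular multigraph on $M$ vertices whose normalized adjacency matrix $P$ satisfies $\|Pf-\avg f\|_2\le\lambda\|f-\avg f\|_2$ for all $f$.
\end{lemma}

\begin{lemma}[\cite{Spi96,GI05}]\label{lem:outer}
For every $\epsilon>0$ there is $\dout\in(0,1)$ such that, for all large $N$, there is an explicit binary code of length $N$ and rate at least $1-\epsilon$ that can be encoded, and decoded from $\dout N$ errors, in deterministic time $O(N)$.\footnote{Lengths not produced directly by these constructions are obtained by placing boundedly many copies of a shorter code side by side and padding. This changes $\dout$ by a constant factor.}
\end{lemma}

\begin{definition}[Score]
Given constants $a,b>0$, the score of $x\in\cX$ against $y\in\cY$ is
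\[
s(x,y)=\begin{cases}a,&y=x,\\ -a/(q-1),&y=\Lambda,\\ -b,&\text{otherwise.}\end{cases}
\]
For words, $s(\bx,\by)$ is the average of $s(x_i,y_i)$ over the positions $i$.
\end{definition}

\paragraph{Parameters:}
Put $\epsilon=(C-R)/11$. Take $a,b$ from Claim~\ref{cl:score} and $\dout$ from Lemma~\ref{lem:outer}, and put $B=\max\{1,b\}$. All scores lie in $[-B,1]$. Set
\[
\xi=\frac{\epsilon\dout}{14B},\qquad \gamma=\frac{\epsilon^2}{64K\ln q},\qquad \lambda=\frac{\gamma\xi}{8K},
\]
where the integer $K\ge1/\epsilon$ is so large that $\exp(-\epsilon K)\le\gamma\xi/2$. Take $D$ from Lemma~\ref{lem:exp}. Let $t$ be a power of two that is sufficiently large in terms of all these constants, and let
\[
k=\lfloor (C-8\epsilon)Kt\log_2q\rfloor,\qquad n_j=tD^j,\qquad L=KD^{2K}t^2 .
\]
Let $\F$ be the field with $t^4$ elements. For $u\in\F$ and $g\in\{0,1\}^k$, let $\hash_u(g)$ be the value at $u$ of the polynomial of degree less than $k$ with coefficient vector $g$.

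Only two parameters depend on $n$ or $r$. Let $N$ be the largest number of the form $D^K\times(\text{perfect square})$ with $KtN\le(1-\epsilon/2)n$. For large $n$ we have $KtN\ge(1-\epsilon)n$. Let $h=\lceil(r+\ln(2K))/\lambda^2\rceil$. If $r\le n/c$ and $c$ is large, then $h\le N/D^K$.

\paragraph{Code layout:}
There are levels $V_0=[N],V_1,\dots,V_K$ of \emph{nodes}, with $|V_j|=N/D^j$. The nodes of $V_0$ are the \emph{packets}. For each $j\in[K]$ we fix the following public structure.
\begin{itemize}
\item The graph of Lemma~\ref{lem:exp} on $V_j$, with matrix $P_j$. We view it as a directed graph in which each node has $D$ outgoing arcs, numbered by $\Z_D$, and $D$ incoming arcs, numbered by $[D]$.
\item A partition of $V_{j-1}$ into \emph{bins} of size $D$, one for each $w\in V_j$. The members of a bin are numbered by $\Z_D$. If the $d$-th arc into $v$ comes from $w$, then $v[d,e]$ denotes member $e$ of the bin of $w$.
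\item A partition of the packets into \emph{districts} of size $D^j$, one for each $w\in V_j$. Packet $i$ lies in the district of $w_j(i)$.
\item A partition of $V_j$ into $h$ \emph{classes}, each of density at most $2/h$.
\end{itemize}

\begin{definition}[Descriptions]
Let $Z_0=\{0,1\}^k$ and $Z_j=(\Z_D\times Z_{j-1})^D$. Elements of $Z_j$ are called descriptions. At a node of $V_j$, a description makes a sequence of $D^j$ \emph{assertions}, defined recursively. At packet $i$, the description $g\in Z_0$ asserts the pair $(i,g)$. At $v\in V_j$, the description $((e_d,z_d))_{d\in[D]}$ makes, for each $d$, the assertions of $z_d$ at $v[d,e_d]$.
\end{definition}

A \emph{tag} at $v\in V_j$ is an element of $T_j=\F^{1+D^{j+1}}$. Its first entry is its \emph{key}. It has one further entry for each arc $w\to v$ and each packet in the district of $w$. Finally, we fix the constant-size \emph{sub-codes} $\cC_j:Z_j\times T_j\to\cX^{n_j}$ given by Claim~\ref{cl:sub}.

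\paragraph{Encoder:}
The message consists of $k$ messages for the code of Lemma~\ref{lem:outer}. Alice encodes each of them, and the $k$ bits in position $i$ form the value $g_i\in\{0,1\}^k$ of packet $i$. The message can be recovered if all but $\dout N$ packets are correct. Let $z^*_i=g_i$. For $j=1,\dots,K$ she proceeds as follows.
\begin{enumerate}
\item For each class of $V_j$ she draws a shift in $\Z_D$ and a key in $\F$, all uniform and independent. Let $\sigma_w$ and $u_w$ be those of the class of $w$.
\item Arc number $e$ out of $w$ \emph{carries} member $e+\sigma_w$ of the bin of $w$. The \emph{children} of $v$ are the nodes $v[d,e_d]$, $d\in[D]$, carried by its incoming arcs. The \emph{true description} of $v$ is $z^*_v=((e_d,z^*_{v[d,e_d]}))_{d\in[D]}$.
\item The \emph{true tag} $\tau^*_v$ has key $u_v$, and each of its entries for a packet $i$ is $\hash_{u_v}(g_i)$.
\item Chunk $j$ is the concatenation of the \emph{blocks} $\bx_v=\cC_j(z^*_v,\tau^*_v)$, $v\in V_j$. Its length is $tN$.
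\end{enumerate}
The remaining $n-KtN$ symbols are zeros, and at least $\lfloor\epsilon n/(2K)\rfloor$ of them follow each chunk.

Every node of $V_{j-1}$ is carried by exactly one arc. Hence the nodes of $V_j$ partition the packets into sets of $D^j$ descendants, and $z^*_v$ asserts exactly the pairs $(i,g_i)$ with $i$ below $v$.

\paragraph{Decoding process:}
Let $\by_v$ be the received version of $\bx_v$. Bob knows neither the shifts nor the keys.

\medskip\noindent{\bf 1. Weights.} For each packet $i$ let $W_i(g)=2^{-k}$ for all $g\in Z_0$. For $j=1,\dots,K$, $v\in V_j$, $z=((e_d,z_d))_d\in Z_j$ and $\tau\in T_j$, compute
\begin{gather*}
\Pi_v(z)=D^{-D}\prod_{d=1}^DW_{v[d,e_d]}(z_d),\qquad
X_v(z,\tau)=\min\Big\{1,\ \frac{\Pi_v(z)}{|T_j|}\,q^{\,n_js(\cC_j(z,\tau),\by_v)}\Big\},\\
W_v(z)=t^{-2}\sum_{\tau\in T_j}X_v(z,\tau).
\end{gather*}

\noindent{\bf 2. Lists.} Node $v$ \emph{announces} $z$ if $W_v(z)\ge t^{-2}$. Let $\cL_j(i)$ be the set of $g$ such that $(i,g)$ is asserted by a description announced at some node of $V_1\cup\dots\cup V_j$. Thus $\emptyset=\cL_0(i)\subseteq\cL_1(i)\subseteq\cdots$. For $v\in V_j$, let $\cA_v$ be the set of $z\in Z_j$ that make, at $v$, at most $\gamma D^j$ assertions $(i,g)$ with $g\notin\cL_{j-1}(i)$.

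\medskip\noindent{\bf 3. Votes.} Let $w_j(i)\to v$ be an arc and let $g\in Z_0$. Define $\vote_v(i,g)$ as the maximum of $s(\cC_j(z,\tau),\by_v)$ over all $z\in\cA_v$ and all tags $\tau$ whose entries for $i$ equal $\hash_u(g)$, where $u$ is the key of $\tau$. If $\cA_v$ is empty, the vote is $-B$. Put
\[
Q_j(i,g)=\frac1D\sum_{\text{arcs }w_j(i)\to v}\vote_v(i,g).
\]

\noindent{\bf 4. Selection.} For packet $i$, a value $g$ \emph{passes at $j$} if $g\in\cL_j(i)$ and $\sum_{l>j}Q_l(i,g)>0$. Bob finds the smallest $j$ at which some value passes and selects the first such value. If no value ever passes he selects $0^k$. He then runs the outer decoder on the selected values.

\paragraph{Adversarial behavior:}
In the analysis we fix the message and Calvin's coins, and allow lookahead $\lfloor\epsilon n/(2K)\rfloor$. Apart from his budget, we use one fact about Calvin. The first $j-1$ received chunks are determined by the shifts and keys of the levels below $j$, which we call the \emph{history before $j$}. So this history determines the lists $\cL_{j-1}(i)$ and the sets $\cA_v$ for $v\in V_j$.

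We record Calvin's actions by the true scores
\[
s_v=s(\bx_v,\by_v),\qquad \bar s_j=\avg_{v\in V_j}s_v .
\]

\section{Code Analysis}\label{sec:analysis}

\paragraph{Existence of a decoding point:}
Claim~\ref{cl:score} chooses the score so that Calvin cannot push the score of the whole codeword below $C-\epsilon$. This one linear constraint replaces the reference trajectories of \cite{CJL15}.

\begin{definition}
The decoding point $\js$ is the smallest $j$ satisfying the \emph{list-decoding condition}
\begin{equation}\label{eq:ld}
\bar s_1+\dots+\bar s_j\ge(C-6\epsilon)K .
\end{equation}
\end{definition}

Claim~\ref{cl:point} shows that $\js$ exists and that the \emph{energy bounding condition}
\begin{equation}\label{eq:eb}
\bar s_{j+1}+\dots+\bar s_K\ge3\epsilon K\qquad\text{for all }j\le\js
\end{equation}
holds. Bob does not need to know $\js$.

\paragraph{The lists contain most packets:}
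The weights at a node sum to at most one (Claim~\ref{cl:sub}), so the lists are short. Call $v$ \emph{saturated} if $X_v(z^*_v,\tau^*_v)=1$, and let $\theta_j$ be the fraction of saturated nodes in $V_j$. A saturated node announces its true description. Up to small terms, score is lost only at saturated nodes, and so \eqref{eq:ld} forces $\sum_{j\le\js}\theta_j\ge\epsilon K$ (Claim~\ref{cl:sat}). Let $\mu_j$ be the fraction of packets with $g_i\notin\cL_j(i)$. The random merges give $\mu_j\le(1-\theta_j)\mu_{j-1}+4\lambda$, and hence $\mu_{\js}\le\gamma\xi$ (Claims~\ref{cl:mix} and~\ref{cl:cover}).

\paragraph{Success of Bob's decoding:}
The keys of a level are independent of the earlier lists. As a result, most nodes $v$ give each wrong list element a vote of at most $-s_v+\epsilon$ (Claims~\ref{cl:good} and~\ref{cl:vote}). After $\js$, most nodes also give the correct value a vote of at least $s_v$. By expansion, almost every packet sees nearly the average score of the suffix. For such a packet, \eqref{eq:eb} shows that no wrong value passes at any $j\le\js$, and that the correct value passes at $\js$ if it is listed (Claim~\ref{cl:decode}). The outer code corrects the other packets.

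\section{Conclusion}

The capacity of causal error-erasure channels is achieved by explicit linear-time codes. For the two binary channels, error probability $2^{-r}$ near capacity costs $\Theta(r)$ private random bits.

Two questions remain. Our constant $c$ grows very quickly as $R$ approaches $C$, and we do not know whether the time and block length can be polynomial in $1/(C-R)$. Also, Theorem~\ref{thm:det} does not determine $\Cdet$ unconditionally. For erasures with $p=1/2-\eta$, any code of relative distance above $p$ works, while $\rho=1$ in \eqref{eq:U} gives $\Cdet\le R_2(1/2-\eta/p)$ for $p\ge1/3$. Thus $\Cdet$ lies between $\Omega(\eta^2)$ and $O(\eta^2\log(1/\eta))$, compared with $C_p=2\eta$. Finding its order of magnitude amounts to finding that of $R_2(1/2-\eta)$.

\appendix

\section{Linear-time codes}\label{app:code}

In this appendix, constants hidden by $O(\cdot)$ may depend on the parameters chosen before $t$, but not on $t$, $n$ or $r$. Table~\ref{tab} lists the notation. If $X$ is a sum of independent random variables in $[0,1]$, then $\E\exp(X)\le\exp(2\E X)$, and so
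\begin{equation}\label{eq:chernoff}
\Pr[X>2\E X+x]\le\exp(-x).
\end{equation}
We also use McDiarmid's inequality: if changing the $i$-th of several independent variables changes $Y$ by at most $\pi_i$, then $\Pr[Y>\E Y+x]\le\exp(-2x^2/\sum_i\pi_i^2)$.

\subsection{Preliminary definitions and technical claims}

Two words over $\cX$ are \emph{close} if they agree in more than a $1/q+\epsilon/4$ fraction of positions.

\begin{claim}\label{cl:score}
There are $a\in(0,1)$ and $b\ge a$ such that:
\begin{enumerate}
\item[(i)] $\avg_{x\in\cX}q^{s(x,y)}\le1$ for every $y\in\cY$;
\item[(ii)] if $\bx$ and $\bx'$ are not close, then $s(\bx,\by)+s(\bx',\by)\le\epsilon$ for every $\by$;
\item[(iii)] if $\by$ arises from $\bx\in\cX^n$ by at most $pn$ errors and $\ps n$ erasures, then $s(\bx,\by)\ge C-\epsilon$.
\end{enumerate}
\end{claim}

\begin{proof}
We take $a=\log_q(q(1-\rho))$ and $b=\log_q(\beta/\rho)$ for some $\rho\in(0,\beta)$. Then $a\in(0,1)$. The average in (i) is $(1-\rho)+\rho=1$ for $y\in\cX$, and is less than $1$ for $y=\Lambda$.

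Let $\kappa=2/\beta-1=(q+1)/(q-1)$. We choose $\rho$ so that (iii) holds and $b\ge\kappa a$. Put
\[
G(\bar p)=a(\alpha(\bar p)-\bar p)-b\bar p .
\]
The score in (iii) is at least $a(1-p-\ps/\beta)-bp=G(p)$. The function $G$ is affine with slope $\kappa a-b$. Since $(1-\rho)a-\rho b=1-H_q(\rho)$, we have
\begin{equation}\label{eq:G}
G(\bar p)=\alpha(\bar p)(1-H_q(\rho))\ge C\qquad\text{if }\bar p\in[0,p]\text{ and }\bar p/\alpha(\bar p)=\rho .
\end{equation}
Note also that $a\to1$ and $b\to\infty$ as $\rho\to0$.

If $p=0$, then $G(p)=aC$, and any small enough $\rho$ works. Otherwise let $\rho_1=p/\alpha(p)\in(0,\beta/2)$. If $b\ge\kappa a$ at $\rho_1$, take $\rho=\rho_1$ and apply \eqref{eq:G} with $\bar p=p$. If not, then by continuity $b=\kappa a$ at some $\rho\in(0,\rho_1)$, and this $\rho$ equals $\bar p/\alpha(\bar p)$ for some $\bar p\in(0,p)$. Now $G$ is constant, and \eqref{eq:G} again gives $G(p)\ge C$.

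For (ii), let $x\ne x'$. Then $s(x,y)+s(x',y)$ is $a-b$, $-2b$ or $-2a/(q-1)$. Each of these is at most $-2a/(q-1)$, because $b\ge\kappa a$. For $x=x'$ the sum is at most $2a$. So if $\bx$ and $\bx'$ agree in a fraction $f\le1/q+\epsilon/4$ of positions, then
\[
s(\bx,\by)+s(\bx',\by)\le2af-\frac{2a(1-f)}{q-1}=\frac{2a(qf-1)}{q-1}\le\epsilon.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:sub}
For sufficiently large $t$ there are sub-codes $\cC_1,\dots,\cC_K$, independent of $n$ and $r$, such that the following hold for every received word, every $j\in[K]$ and every $v\in V_j$.
\begin{enumerate}
\item[(a)] $\sum_zW_v(z)\le1$, and $|\cL_j(i)|\le L$ for every packet $i$.
\item[(b)] Let $z^*\in Z_j$ and $S=(\cA_v\cup\{z^*\})\times T_j$. Fewer than $2t^3$ elements of $S$ have an image under $\cC_j$ that is close to the image of another element of $S$.
\end{enumerate}
\end{claim}

\begin{proof}
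We choose the sub-codes in order. Given the earlier ones, we show that a uniformly random function $\cC_j$ works with probability tending to $1$ as $t\to\infty$.

(a) Let $\cW_0$ consist of the constant function $2^{-k}$ on $Z_0$. Step~1 of the decoder computes a function on $Z_j$ from $D^2$ functions on $Z_{j-1}$ and a word in $\cY^{n_j}$. Let $\cW_j$ be the set of all its outputs when the $D^2$ functions range over $\cW_{j-1}$ and the word is arbitrary. By induction on $j$, the number of such inputs is $|\cW_{j-1}|^{D^2}(q+1)^{n_j}=\exp(O(t))$. Moreover $W_v\in\cW_j$ for every $n$, every $v\in V_j$ and every received word.

Suppose every member of $\cW_{j-1}$ sums to at most $1$, and fix one input. Then $\sum_z\Pi_v(z)\le1$. Over the choice of $\cC_j$, the variables $X_v(z,\tau)\in[0,1]$ are independent. By Claim~\ref{cl:score}(i), $\E X_v(z,\tau)\le\Pi_v(z)/|T_j|$. By \eqref{eq:chernoff}, their sum exceeds $t^2$ with probability at most $\exp(2-t^2)$. A union bound over the inputs shows that, with probability tending to $1$, every member of $\cW_j$ sums to at most $1$.

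Each node then announces at most $t^2$ descriptions. A node has the form $v[d,e]$ for at most $D$ nodes $v$ of the next level. Hence at most $D^l$ nodes of $V_l$ can make an assertion about a given packet $i$. It follows that $|\cL_j(i)|\le\sum_{l=1}^jD^l\cdot t^2\cdot D^l\le L$.

(b) Each assertion of a description in $Z_j$ is reached by a sequence of $j$ pairs $(d,e)$. There are $D^{2j}$ such sequences, and from $v$ each of them leads to a fixed packet. So $\cA_v$ is determined by assigning a list of at most $L$ values to each sequence. Letting this assignment and $z^*$ be arbitrary, we obtain a family of at most
\[
(2^k+1)^{LD^{2j}}|Z_j|=\exp(O(t^3))
\]
sets $S$. This family does not depend on $n$.

To specify a member of $\cA_v$, we give its entries from $\Z_D$ and say which assertions lie outside the lists; there are $O(1)$ choices. We then give the values. Since $2^k\le q^{Kt}$, and since $L$ and $|T_j|$ are $t^{O(1)}$, for large $t$ we get
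\[
|S|\le O(1)\cdot L^{D^j}2^{k\gamma D^j}|T_j|\le t^{O(1)}\exp(\epsilon^2n_j/64)\le\exp(\epsilon^2n_j/32).
\]

Join two elements of $S$ if their images are close. If at least $2t^3$ vertices are not isolated, this graph contains a forest with $t^3$ edges. Along the edges of a fixed forest, the differences of the images are independent and uniform in $\Z_q^{n_j}$. By Hoeffding's inequality each edge is present with probability at most $\exp(-\epsilon^2n_j/8)$. So the probability that (b) fails for $S$ is at most
\[
\big(|S|^2\exp(-\epsilon^2n_j/8)\big)^{t^3}\le\exp(-\epsilon^2t^4/16).
\]
A union bound over the $\exp(O(t^3))$ sets completes the proof.
\end{proof}

\subsection{Establishing the existence of the decoding point}

\begin{claim}\label{cl:point}
The point $\js$ exists, and \eqref{eq:eb} holds.
\end{claim}

\begin{proof}
By Claim~\ref{cl:score}(iii), the scores of all $n$ positions sum to at least $(C-\epsilon)n$. The padding contributes at most $\epsilon n$. Hence $tN\sum_{j=1}^K\bar s_j\ge(C-2\epsilon)n\ge(C-2\epsilon)KtN$, and $\js$ exists. Each $\bar s_j$ is at most $1\le\epsilon K$. By minimality of $\js$ we get $\bar s_1+\dots+\bar s_j\le(C-5\epsilon)K$ for $j\le\js$. Subtracting gives \eqref{eq:eb}.
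\end{proof}

\subsection{List decoding properties}

\begin{claim}\label{cl:sat}
For every choice of the shifts and keys, $\theta_1+\dots+\theta_{\js}\ge\epsilon K$.
\end{claim}

\begin{proof}
Let $\Delta_v=-\log_qW_v(z^*_v)$. This is finite, and is nonnegative by Claim~\ref{cl:sub}(a). We have $W_v(z^*_v)\ge t^{-2}X_v(z^*_v,\tau^*_v)$. For large $t$ we also have $\log_q(t^2D^D|T_j|)=O(\log t)\le\epsilon n_j$. So if $v\in V_j$ is not saturated, then
\[
\Delta_v\le\sum_{v'\text{ child of }v}\Delta_{v'}+n_j(\epsilon-s_v).
\]
If $v$ is saturated, then $\Delta_v\le\epsilon n_j$. Since $s_v\le1$, the same inequality then holds with $n_j$ added to the right side.

Put $\bar\Delta_j=\frac1{tN}\sum_{v\in V_j}\Delta_v$. Each node of $V_{j-1}$ is a child exactly once, and $|V_j|n_j=tN$. Summing over $V_j$ gives
\[
\bar\Delta_j\le\bar\Delta_{j-1}+\epsilon-\bar s_j+\theta_j .
\]
Also $\bar\Delta_0=(k/t)\log_q2\le(C-8\epsilon)K$. With \eqref{eq:ld} we obtain
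\[
0\le\bar\Delta_{\js}\le(C-8\epsilon)K+\epsilon K-(C-6\epsilon)K+\sum_{j\le\js}\theta_j.\qedhere
\]
\end{proof}

For $v\in V_j$, let $F_j(v)$ be the fraction of the packets $i$ below $v$ with $g_i\notin\cL_{j-1}(i)$. Thus $\avg F_j=\mu_{j-1}$.

\begin{claim}\label{cl:mix}
For each $j\in[K]$, with probability at least $1-\exp(-\lambda^2h)$,
\begin{equation}\label{eq:mix}
\|F_j-\mu_{j-1}\|_1\le4\lambda .
\end{equation}
\end{claim}

\begin{proof}
Condition on the history before $j$. For $v'\in V_{j-1}$, the fraction $f(v')\in[0,1]$ of packets below $v'$ with $g_i\notin\cL_{j-1}(i)$ is now fixed. Let $\bar f(w)$ be the average of $f$ over the bin of $w$. For a class $J\subseteq V_j$, let $\pi_J\le2/h$ be its density, and put
\[
Y_J(v)=\frac1D\sum_{\text{arcs }w\to v,\ w\in J}\big(f(\text{node carried by the arc})-\bar f(w)\big).
\]
Then $F_j-P_j\bar f=\sum_JY_J$. Each arc carries a uniform member of its bin, and different classes have independent shifts. So for fixed $v$ the variables $Y_J(v)$ are independent with mean zero. They satisfy $|Y_J(v)|\le(P_j\mathbf 1_J)(v)$. Since $h\ge\lambda^{-2}$,
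\[
\E\|F_j-P_j\bar f\|_2^2\le\sum_J\|P_j\mathbf 1_J\|_2^2\le\sum_J(\pi_J^2+\lambda^2\pi_J)\le\frac2h+\lambda^2\le3\lambda^2 .
\]
Moreover $\|P_j\bar f-\mu_{j-1}\|_2\le\lambda$. Hence $\E\|F_j-\mu_{j-1}\|_1\le(\sqrt3+1)\lambda\le3\lambda$.

Changing the shift of $J$ affects a fraction $\pi_J$ of the arcs, so it changes $\|F_j-\mu_{j-1}\|_1$ by at most $\pi_J$. As $\sum_J\pi_J^2\le2/h$, McDiarmid's inequality gives the claim.
\end{proof}

\begin{claim}\label{cl:cover}
Suppose \eqref{eq:mix} holds for all $j$. Then $\mu_{\js}\le\gamma\xi$. Moreover, for each $j>\js$, at most a fraction $\xi$ of the nodes $v\in V_j$ have $z^*_v\notin\cA_v$.
\end{claim}

\begin{proof}
A saturated node $v\in V_j$ announces $z^*_v$, so $g_i\in\cL_j(i)$ for all $i$ below it. Therefore
\[
\mu_j\le\avg_{v\in V_j}\big(F_j(v)\,\mathbf 1[v\text{ is not saturated}]\big)\le(1-\theta_j)\mu_{j-1}+4\lambda .
\]
Iterating from $\mu_0=1$ and using Claim~\ref{cl:sat}, we get $\mu_{\js}\le\exp(-\epsilon K)+4K\lambda\le\gamma\xi$.

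For $j>\js$ we have $\avg F_j=\mu_{j-1}\le\gamma\xi$, because the lists only grow. Since $z^*_v\notin\cA_v$ exactly when $F_j(v)>\gamma$, Markov's inequality gives the second statement.
\end{proof}

\subsection{Utilizing the energy bounding condition}

\begin{definition}
A node $v\in V_j$ is \emph{good} if both of the following hold.
\begin{enumerate}
\item[(G1)] $\bx_v$ is not close to $\cC_j(z,\tau)$ for any $z\in\cA_v$ and $\tau\ne\tau^*_v$.
\item[(G2)] $\hash_{u_v}(g)\ne\hash_{u_v}(g_i)$ for every packet $i$ with an entry in the tags at $v$ and every $g\in\cL_{j-1}(i)\setminus\{g_i\}$.
\end{enumerate}
\end{definition}

\begin{claim}\label{cl:good}
For each $j\in[K]$, with probability at least $1-\exp(-\lambda^2h)$, all but a fraction $2\xi$ of the nodes of $V_j$ are good.
\end{claim}

\begin{proof}
Condition on the history before $j$ and on the shifts of level $j$. This fixes $z^*_v$, $\cA_v$ and the lists $\cL_{j-1}(i)$. Whether $v$ is good now depends only on $u_v$. Different keys give different true tags, so by Claim~\ref{cl:sub}(b), (G1) fails for at most $2t^3$ keys. Two distinct values have the same hash for fewer than $k$ keys, so (G2) fails for at most $D^{j+1}Lk=O(t^3)$ keys. There are $t^4$ keys in all. For large $t$, therefore, $v$ fails to be good with probability at most $\xi$.

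The key of a class $J$ changes the fraction of good nodes by at most its density $\pi_J$. By McDiarmid's inequality, the fraction of nodes that are not good exceeds $2\xi$ with probability at most $\exp(-\xi^2h)\le\exp(-\lambda^2h)$.
\end{proof}

\begin{claim}\label{cl:vote}
Let $w_j(i)\to v$ be an arc. If $z^*_v\in\cA_v$, then $\vote_v(i,g_i)\ge s_v$. If $v$ is good, then $\vote_v(i,g)\le-s_v+\epsilon$ for all $g\in\cL_{j-1}(i)\setminus\{g_i\}$.
\end{claim}

\begin{proof}
For the first statement, the pair $(z^*_v,\tau^*_v)$ takes part in the maximum. For the second, let $(z,\tau)$ take part in the maximum for $g$. By (G2), $\tau\ne\tau^*_v$. By (G1), $\cC_j(z,\tau)$ is not close to $\bx_v$, and Claim~\ref{cl:score}(ii) applies. If $\cA_v$ is empty, the vote is $-B\le-s_v$.
\end{proof}

\begin{claim}\label{cl:decode}
If the events of Claims~\ref{cl:mix} and~\ref{cl:good} hold for all $j$, then Bob selects $g_i$ for all but $\dout N$ packets $i$.
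\end{claim}

\begin{proof}
Let $M_j\subseteq V_j$ consist of the nodes that are not good and, if $j>\js$, also of the nodes with $z^*_v\notin\cA_v$. By Claim~\ref{cl:cover}, its density is at most $3\xi$. Regard $s_v$ as a function $s^{(j)}$ on $V_j$, and define
\[
E(i)=\sum_{j=1}^K\Big(\big|(P_js^{(j)})(w_j(i))-\bar s_j\big|+2B\,(P_j\mathbf 1_{M_j})(w_j(i))\Big).
\]
For a uniform packet $i$, the node $w_j(i)$ is uniform in $V_j$. Lemma~\ref{lem:exp} gives $\|P_js^{(j)}-\bar s_j\|_1\le\lambda B$. Hence
\[
\avg E\le K(\lambda B+6B\xi)\le7BK\xi=\epsilon K\dout/2 .
\]
So $E(i)>\epsilon K$ for at most a fraction $\dout/2$ of the packets. Also $\mu_{\js}\le\gamma\xi\le\dout/2$. It remains to show that Bob selects $g_i$ whenever $E(i)\le\epsilon K$ and $g_i\in\cL_{\js}(i)$.

Votes and scores lie in $[-B,B]$. So at every node the two bounds of Claim~\ref{cl:vote} hold with an additional loss of $2B$. Let $j\le\js$ and $g\in\cL_j(i)\setminus\{g_i\}$. Then $g\in\cL_{l-1}(i)$ for all $l>j$. By Claim~\ref{cl:vote} and \eqref{eq:eb},
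\[
\sum_{l>j}Q_l(i,g)\le\sum_{l>j}(-\bar s_l+\epsilon)+E(i)\le-3\epsilon K+\epsilon K+\epsilon K<0 .
\]
Thus no wrong value passes at any $j\le\js$. In the same way,
\[
\sum_{l>\js}Q_l(i,g_i)\ge\sum_{l>\js}\bar s_l-E(i)\ge2\epsilon K>0,
\]
so $g_i$ passes at $\js$. Therefore Bob selects $g_i$.
\end{proof}

\subsection{Summary and proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Error.} By Claims~\ref{cl:mix}, \ref{cl:good} and~\ref{cl:decode}, the outer decoder returns the message except with probability $2K\exp(-\lambda^2h)\le2^{-r}$. This holds for every message and every adversary with lookahead at most $\lfloor\epsilon n/(2K)\rfloor$.

\emph{Rate.} The message has at least $(1-\epsilon)Nk$ bits, and $KtN\ge(1-\epsilon)n$. So the rate is at least
\[
(1-\epsilon)^2\,\frac{k\log_q2}{Kt}\ge(1-\epsilon)^2(C-9\epsilon)\ge C-11\epsilon=R .
\]

\emph{Randomness.} Both $D$ and $t$ are powers of two, so Alice uses exactly $Kh\log_2(Dt^4)$ random bits. This is at most a constant times $r$.

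\emph{Time and explicitness.} The sets $Z_j$, $T_j$, $\cW_j$ and the sub-codes are finite objects independent of $n$ and $r$. They are stored in tables of constant size. In particular, $W_v$ is stored as an index into $\cW_j$ and is computed by a table lookup. Votes, and the sums compared with zero in Step~4, also take only constantly many values. Thus the encoder and Steps~1--4 of the decoder spend constant time per node, and there are at most $2N$ nodes. The outer code is used $k$ times, in linear time. It and the graphs are explicit, and all partitions can be taken to consist of intervals.

Taking $c$ large enough in terms of $q,p,\ps,R$ gives all three statements.
\end{proof}

\begin{table}[ht]
\centering
\caption{Table of parameters}\label{tab}
\begin{tabular}{|c|l|c|}
\hline
symbol & description & value\\ \hline
$\epsilon$ & slack in the rate & $(C-R)/11$\\
$B$ & bound on the scores & $\max\{1,b\}$\\
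$\xi$ & scale of the fraction of exceptional nodes & $\epsilon\dout/(14B)$\\
$K$ & number of chunks & large constant\\
$\gamma$ & tolerance in the sets $\cA_v$ & $\epsilon^2/(64K\ln q)$\\
$\lambda$, $D$ & expansion and degree & $\lambda=\gamma\xi/(8K)$\\
$t$ & symbols per packet in each chunk & large power of two\\
$k$ & bits per packet & $\lfloor(C-8\epsilon)Kt\log_2q\rfloor$\\
$n_j$ & length of a block in chunk $j$ & $tD^j$\\
$L$ & bound on the list size & $KD^{2K}t^2$\\
$N$ & number of packets & about $(1-\epsilon/2)n/(Kt)$\\
$h$ & number of classes per level & $\lceil(r+\ln(2K))/\lambda^2\rceil$\\ \hline
\end{tabular}
\end{table}

\section{Encoders with little or no randomness}\label{app:rand}

Here the channel is binary. Put $\nu=1$ for erasures and $\nu=2$ for bit-flips, so that $\omega=2\nu p\in(0,1)$. For an integer $w\ge0$, two words can be turned into the same received word with at most $w$ corruptions each if and only if their distance is at most $\nu w$.

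\subsection{Two attacks}

\begin{claim}\label{cl:attack}
Let $R>U_p[R_2]$. There is $\zeta>0$ such that, for all large $n$, every code of rate at least $R$ with $r$ random bits has average error at least $\zeta2^{-r-4}$ against some causal adversary.
\end{claim}

\begin{proof}
Choose an admissible $\rho$ with $U:=(1-\omega)I(\rho)+\omega R_2(\delta_\rho)<R$, and let $0<\zeta<\min\{\omega,R-U\}$. The \emph{prefix} of a word is its first $T=\lceil(1-\omega+\zeta)n\rceil$ bits, and the rest is its \emph{suffix}. The input of the encoder is uniform on $\Omega=\cU\times\{0,1\}^r$. Partition $\Omega$ into \emph{groups} according to the prefix of the codeword. A group is \emph{large} if it has at least $2^{r+1}/\zeta$ members, and \emph{small} otherwise.

\medskip\noindent\emph{Case 1: at least half of $\Omega$ lies in large groups.}
Calvin leaves the prefix intact and picks a uniform member of its group, with codeword $\bx'$. On the erasure channel he erases the positions where the transmitted word $\bx$ differs from $\bx'$. On the bit-flip channel he tosses a fair coin, and flips either the odd-numbered or the even-numbered of these positions. He stops if his budget runs out.

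Condition on a large group. Alice's member and Calvin's member are independent and identically distributed. So they disagree at each suffix position with probability at most $1/2$, and their expected distance is at most $(\omega-\zeta)n/2$. By Markov's inequality, the distance exceeds $\nu\lfloor pn\rfloor$ with probability at most $1-\zeta/\omega+o(1)\le1-\zeta$. The two messages coincide with probability at most $\zeta/2$.

Hence with probability at least $\zeta/2$ the messages differ and the distance is at most $\nu\lfloor pn\rfloor$. On this event the budget suffices, and the law of the received word is unchanged when the two members are exchanged. So Bob errs with conditional probability at least $1/2$. The average error is at least $\zeta/8$.

\medskip\noindent\emph{Case 2: at least half of $\Omega$ lies in small groups.}
Let $w=\lfloor\rho(1-\omega)n\rfloor\le\lfloor pn\rfloor$ and $d=\nu(\lfloor pn\rfloor-w)=\delta_\rho\omega n+O(1)$. For large $n$ we have $d+1\ge\delta_\rho(n-T)$, and therefore
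\[
A(n-T,d+1)\le2^{n(\omega R_2(\delta_\rho)+o(1))}.
\]
For bit-flips let $\cE$ be the set of all patterns of $w$ flips in the prefix. For erasures let $\cE$ contain only the pattern that erases the first $w$ bits. The number of possible received prefixes, divided by $|\cE|$, is at most $2^T/\binom Tw$ or $2^{T-w}$ respectively. In both cases this ratio is at most $2^{n((1-\omega)I(\rho)+\zeta+o(1))}$.

For a received prefix $\by$, let $\Omega_\by$ be the set of members of small groups whose prefix is turned into $\by$ by a pattern in $\cE$. Then $\sum_\by|\Omega_\by|\ge|\Omega||\cE|/2$. Join two members of $\Omega_\by$ if their messages differ and their suffixes are at distance at most $d$. Fix a maximal matching in this graph.

Among the unmatched members, take one for each message that occurs. Their suffixes have pairwise distance more than $d$. So at most $2^rA(n-T,d+1)$ members of $\Omega_\by$ are unmatched. Summed over $\by$, this is at most $|\cE|\,2^r2^{n(U+\zeta+o(1))}\le|\Omega||\cE|/4$. Hence the matchings contain at least $|\Omega||\cE|/8$ pairs in total. For each pair fix a received suffix that both members can reach with at most $\lfloor pn\rfloor-w$ corruptions.

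Calvin applies a uniform pattern from $\cE$ to the prefix, producing $\by$. He then guesses a uniform member of Alice's group. If the guess is matched in $\Omega_\by$, he applies the pattern that would turn its suffix into the suffix fixed for its pair. This is within budget whether or not the guess is right.

Each combination of an input and a pattern from $\cE$ has probability $1/(|\Omega||\cE|)$. In a small group the guess is right with probability at least $\zeta2^{-r-1}$. Given a right guess, Bob errs on at least one member of each pair. So the average error is at least $\frac18\zeta2^{-r-1}$.
\end{proof}

\subsection{Separation from the capacity}

We use the first bound of McEliece {\it et al.}~\cite{MRRW77} and the Elias--Bassalygo bound (see \cite[Chapter~5]{vL99}). For $0\le\delta\le1/2$ they state that
\begin{align}
R_2(\delta)&\le H\big(\tfrac12-\sqrt{\delta(1-\delta)}\big),\label{eq:mrrw}\\
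R_2(\delta)&\le\Psi(1-2\delta),\qquad
\Psi(x)=1-H\Big(\frac{1-\sqrt x}2\Big)=\frac1{\ln2}\sum_{i\ge1}\frac{x^i}{2i(2i-1)}.\label{eq:elias}
\end{align}

\begin{claim}\label{cl:sep}
$U_p[R_2]<C_p$.
\end{claim}

\begin{proof}
For erasures, \eqref{eq:mrrw} gives $R_2(\delta_\rho)=O(\rho^2\log(1/\rho))$ as $\rho\to0$. So for small $\rho>0$ we have $(1-\omega)(1-\rho)+\omega R_2(\delta_\rho)<1-\omega=C_p$.

For bit-flips, substitute $\rho=\bar p/\alpha(\bar p)$ in \eqref{eq:cap}. Then $\alpha(\bar p)=(1-\omega)/(1-4\rho)$, and
\[
C_p=(1-\omega)\min_{0\le\rho\le p}\Gamma(\rho),\qquad \Gamma(\rho)=\frac{1-H(\rho)}{1-4\rho}.
\]
Let $\rho$ be a minimizer. It is positive, since $H$ has infinite slope at $0$. Put $x=1-2\delta_\rho=\rho/p-4\rho$, so that $0<x\le1-4\rho$. By the series in \eqref{eq:elias}, both $\Psi(x)$ and $\Psi(x)/x$ are increasing. Hence
\[
\frac{R_2(\delta_\rho)}x\le\frac{\Psi(x)}x\le\frac{\Psi(1-4\rho)}{1-4\rho}<\frac{\Psi((1-2\rho)^2)}{1-4\rho}=\Gamma(\rho).
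\]
Since $\omega x=4\rho(1-\omega)$, we conclude that
\[
U_p[R_2]<(1-\omega)(1-4\rho)\Gamma(\rho)+\omega x\,\Gamma(\rho)=(1-\omega)\Gamma(\rho)=C_p.\qedhere
\]
\end{proof}

\subsection{Deterministic codes}

\begin{claim}\label{cl:detach}
Deterministic codes achieve every rate $0<R<U_p[1-H]$ with vanishing average error.
\end{claim}

\begin{proof}
Let $0<\zeta<\min\{1-\omega,\,U_p[1-H]-R\}$. The prefix now has length $T=\lfloor(1-\omega-\zeta)n\rfloor$. Messages are pairs $(m,m')\in[M]\times[n]$ with $M=\lceil2^{Rn}\rceil$. The codeword of $(m,m')$ has prefix $\psi_1(m)$ and suffix $\psi_2(m,m')$. Bob considers the codewords that can produce the received word with at most $pn$ corruptions. He outputs one that needs the fewest corruptions in the prefix.

For an integer $0\le w\le\min\{pn,T\}$, let $\pi_1(w)=2^{w-T}$ for erasures and $\pi_1(w)=\binom Tw2^{-T}$ for bit-flips. Let $\pi_2(w)$ be the fraction of all suffixes that lie in a ball of radius $\nu(pn-w)$. With $\rho=w/((1-\omega)n)$, the entropy bounds on binomial sums give
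\[
\pi_1(w)\le2^{-n(1-\omega)I(\rho)+\zeta n+1},\qquad \pi_2(w)\le2^{-n\omega(1-H(\delta_\rho))}.
\]
Thus $M\pi_1(w)\pi_2(w)\le2^{-\Omega(n)}$, uniformly in $w$. Also $\pi_2(w)\le\pi_2(0)\le2^{-\Omega(n)}$, because $\nu pn=\omega n/2$ and the suffix has length at least $(\omega+\zeta)n$.

For a received prefix $\by$, let $\cL(\by,w)$ be the set of $m$ such that exactly $w$ corruptions turn $\psi_1(m)$ into $\by$. Apply \eqref{eq:chernoff} to a random $\psi_1$ and take a union bound. This lets us fix $\psi_1$ with $|\cL(\by,w)|\le2M\pi_1(w)+n^2$ for all $\by$ and $w$.

Now choose $\psi_2$ uniformly at random. Call $m'$ \emph{bad for $(m,\by)$} if, for some $w$, the word $\psi_2(m,m')$ is within distance $\nu(pn-w)$ of a suffix $\psi_2(\tilde m,\tilde m')$ with $\tilde m\in\cL(\by,w)\setminus\{m\}$. Condition on all suffixes with $\tilde m\ne m$. The $n$ values of $m'$ are then bad independently, each with probability at most
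\[
\sum_wn\big(2M\pi_1(w)+n^2\big)\pi_2(w)\le2^{-\Omega(n)}.
\]
So more than $\sqrt n$ of them are bad with probability at most $2^{n-\Omega(n^{3/2})}$. By a union bound, with probability $1-o(1)$ this happens for no pair $(m,\by)$.

Call $(m,m')$ \emph{crowded} if $\psi_2(m,m')$ is within distance $\nu pn$ of $\psi_2(m,\tilde m')$ for some $\tilde m'\ne m'$. The expected fraction of crowded messages is at most $n\pi_2(0)=o(1)$. Fix $\psi_2$ so that this fraction is $o(1)$ and at most $\sqrt n$ values are bad for each $(m,\by)$.

Suppose Bob outputs a wrong message whose prefix needs $w$ corruptions. The true prefix needs at least $w$. So both suffixes reach the received suffix with at most $pn-w$ corruptions, and their distance is at most $\nu(pn-w)$. Hence $(m,m')$ is crowded, or $m'$ is bad for $(m,\by)$. By causality, $m'$ is independent of $(m,\by)$. The average error is therefore at most $n^{-1/2}+o(1)$.
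\end{proof}

\subsection{Summary and proofs of Theorems~\ref{thm:rand} and~\ref{thm:det}}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
By Claim~\ref{cl:sep} we can choose $R$ with $U_p[R_2]<R<C_p$. Take $\zeta$ from Claim~\ref{cl:attack}, and let $c=\min\{C_p-R,\ \zeta/16\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The three inequalities are Claim~\ref{cl:detach}, Claim~\ref{cl:attack} with $r=0$, and Claim~\ref{cl:sep}.
\end{proof}

\end{document}
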